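\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[mathscr]{euscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathscr S}
\newcommand{\CP}{\mathbb{CP}^\infty_{-1}}
\newcommand{\p}{\partial}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Rel}{\operatorname{Rel}}

\begin{document}

\title{Surfaces in a non-simply connected space and the homology of partial Torelli groups}
\author{Claude}
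\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohen and Madsen computed, in a stable range, the homology of the space of genus $g$ surfaces in a simply connected space $X$. We extend their theorem to spaces whose fundamental group is solvable of finite rank. The range has the optimal slope $2/3$, and the fundamental group only shifts the genus by a constant. We also show that for any $X$, stability in degree zero implies stability in a linear range. For finitely generated residually finite fundamental groups, this happens exactly when the group is virtually solvable of finite rank. Finally, we construct a finitely generated group for which stability fails even one path component at a time.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper concerns the space of surfaces in a background space that need not be simply connected. Let $X$ be a connected CW complex with basepoint $x_0$ and fundamental group $G$. Let $F_{g,n}$ be a compact connected oriented surface of genus $g$ with $n$ boundary circles, and fix $\gamma:\p F_{g,n}\to X$. Following Cohen and Madsen \cite{CM}, put
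$$
\Sp_{g,n}(X;\gamma)=E\Diff(F_{g,n},\p)\times_{\Diff(F_{g,n},\p)}\Map_\gamma(F_{g,n},X).
$$
Here diffeomorphisms preserve the orientation and fix the boundary, and maps restrict to $\gamma$.

When $n\geq1$ we fix an interval $I$ in the first boundary circle, and deform $\gamma$ so that $\gamma(I)=x_0$. Attaching along $I$ a one-holed torus $T$, mapped to $x_0$, gives
$$
T_\#:\Sp_{g-1,n}(X;\gamma)\to\Sp_{g,n}(X;\gamma).
$$
We write $\Rel_q(g,n)$ for the integral relative homology of this map.

The map $T_\#$ does not change the image of the fundamental group of the surface. Let $\Sp^\circ_{g,n}(X;\gamma)$ be the union of the path components where this image is all of $G$. For $n\ge1$, every other component is a component of this kind for a covering space of $X$. The Pontryagin--Thom construction, followed by a translation, gives
$$
\alpha:\Sp^\circ_{g,n}(X;\gamma)\longrightarrow\Omega^\infty_0(\CP\wedge X_+).
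$$
The subscript denotes the union of the components lying over $0\in\pi_0\CP\cong\Z$. These components are indexed by $H_2(X)$.

For simply connected $X$, Cohen and Madsen proved that $\alpha$ is a homology isomorphism in a range of slope $1/2$, generalizing the Madsen--Weiss theorem \cite{MW}. Boldsen \cite{Bol} and Randal-Williams \cite{RW} raised the slope to $2/3$. For general $X$, Galatius and Randal-Williams \cite{GRW2} proved that $\alpha$ is a homology isomorphism in the limit $g\to\infty$, but this gives no information in any finite genus. Putman \cite{Put} obtained stable ranges for $X=BG$ and $n=1$. His slope is $1/(r+2)$ when $G$ is abelian with $r$ generators, and $1/(|G|+2)$ when $G$ is finite.

We show that for solvable groups the slope need not depend on the group. A group has \emph{rank} at most $r$ if each of its finitely generated subgroups can be generated by $r$ elements. For solvable $G$, let $r(G)$ be the minimum of $\sum_i\operatorname{rank}(G_i/G_{i-1})$ over all series $1=G_0\lhd\dots\lhd G_t=G$ with abelian quotients. This number is finite for polycyclic groups, and is at most $\log_2|G|$ for finite solvable groups.

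\begin{theorem}\label{main}
Suppose that $G=\pi_1X$ is solvable and $r=r(G)<\infty$.
\begin{enumerate}
\item For all $n\geq1$ and all $\gamma$, we have $\Rel_q(g,n)=0$ for $3q\leq2(g-r)-2$.
\item Suppose also that $G$ is finitely generated, and that $\gamma_*[\p F_{g,n}]=0$ in $H_1(X)$. Then for all $n\geq0$,
$$
\alpha_*:H_q(\Sp^\circ_{g,n}(X;\gamma))\longrightarrow H_q(\Omega^\infty_0(\CP\wedge X_+))
$$
is an isomorphism for $3q\leq2(g-r)-3$.
\end{enumerate}
\end{theorem}

The slope $2/3$ is optimal for every $X$. The shift by $r$ is also needed: part (1) is sharp in degree zero when $X$ is the $r$-torus. Both facts are proved in Section \ref{sharp}. In high dimensions, stability theorems for virtually polycyclic fundamental groups were proved by Friedrich \cite{Fri}.

For a homomorphism $\mu:\pi_1F_{g,1}\to G$, Putman's \emph{partial Torelli group} $\Gamma_g(\mu)$ is the stabilizer of $\mu$ in the mapping class group $\Gamma_{g,1}$. We keep the name $\mu$ for its extension over additional handles by the trivial homomorphism.

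\begin{corollary}\label{torelli}
Let $G$ be solvable with $r=r(G)<\infty$, and let $g\geq\frac32(q+1)+r$. Then $H_q(\Gamma_g(\mu))\to H_q(\Gamma_{g+1}(\mu))$ is an isomorphism. If $G$ is also finite, then $H^q(\Gamma_g(\mu);\Q)$ is the degree $q$ part of $\Q[\kappa_1,\kappa_2,\dots]$.
\end{corollary}

For comparison, Putman's range for abelian $G$ is $g\geq(r+2)q+2r+2$. Our second result says which background spaces have a linear stable range at all.

\begin{theorem}\label{criterion}
For any connected $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] For some $m\geq1$, the map $T_\#:\Sp_{m-1,1}(X;\gamma)\to\Sp_{m,1}(X;\gamma)$ is onto on $\pi_0$ for all $\gamma$.
\item[(b)] There are $\lambda>0$ and $c\ge 0$ such that $\Rel_q(g,n)=0$ for $q<\lambda(g-c)$, for all $n\geq1$ and all $\gamma$.
\end{enumerate}
If $G$ is finitely generated and residually finite, they are also equivalent to:
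\begin{enumerate}
\item[(c)] $G$ has a solvable subgroup $H$ of finite index with $r(H)<\infty$.
\end{enumerate}
If $G\neq1$ is finite and has a chain of subgroups from $1$ to $G$ with successive indices $k_i$, then (b) holds with $\lambda=1/(1+\max k_i)$ and $c=\sum(k_i-1)$.
\end{theorem}

For the symmetric group on $d$ letters this gives slope $1/(d+1)$ in place of $1/(d!+2)$. The principle that stability in degree zero governs higher stability appears in \cite[Theorem 1.1]{RW}, and for Hurwitz spaces in \cite{Ma}. The hypothesis in \cite{RW} concerns all gluing maps, and it fails for $\Sp_{g,n}(X;\gamma)$ when $G\neq1$.

Since the limit is known for all $X$, one might expect each individual sequence of path components of $\Sp^\circ_{g,n}(X;\gamma)$ to stabilize. This is false.

\begin{theorem}\label{counter}
There are a finitely generated group $G$ and a surjection $\mu:\pi_1F_{k,1}\to G$, trivial on the boundary loop, such that
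$$
H_1(\Gamma_{g-1}(\mu);\Q)\to H_1(\Gamma_g(\mu);\Q)
$$
fails to be surjective for every $g>k$.
\end{theorem}

The key to Theorem \ref{main} is a result about a single surface. The coefficient systems used in \cite{CM} have infinite degree when $G\ne1$, and the following theorem takes the place of the degree bound. For $\rho:\pi_1F\to G$, let $P(F;\rho)$ be the poset of subsurfaces of positive genus that are split off from $F$ by an arc joining the ends of $I$, and on which $\rho$ is trivial.

\begin{theorem}\label{acyclic}
If $G$ is solvable with $r=r(G)<\infty$ and $n\geq1$, then $P(F_{g,n};\rho)$ is $(g-r-2)$-acyclic.
\end{theorem}

For abelian $G$, Putman's closely related complex of tethered tori was known to be $\frac{g-2r-3}{r+2}$-connected \cite{Put}. We obtain the case $G=\Z$ from Minahan's theorem on homologous curves \cite{Min} and a theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}. That case is sharp enough to give finite cyclic groups by a simplicial resolution, and the bounds then add up under group extensions.

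Two questions remain open here. We do not know whether slope $2/3$ holds for non-solvable finite groups. We also do not know whether the group in Theorem \ref{counter} can be taken to be finitely presented.

Section 1 proves Theorem \ref{acyclic}. Section 2 deduces Theorem \ref{main}(1) and Theorem \ref{criterion}. Section 3 completes the proof of Theorem \ref{main} and discusses sharpness. Section 4, which is independent of the others, proves Theorem \ref{counter}.

\section{Subsurfaces with trivial monodromy}

\subsection{Split subsurfaces}

For a simplicial complex or poset $Y$, let $C(Y)$ be the augmented simplicial chain complex, graded so that a simplex with $p$ vertices has degree $p$. The empty simplex spans degree $0$. A chain complex has \emph{height} at least $t\in\R$ if its homology vanishes in degrees less than $t$. We write $\hgt Y=\hgt C(Y)$. Thus $\hgt Y\geq0$ always, and $\hgt Y\geq k+2$ means that $Y$ is $k$-acyclic.

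Our complexes consist of free abelian groups, so lower bounds on height add under tensor products. The shift $[k]$ raises height by $k$. A complex has height at least $t$ if the quotients of some finite filtration do. The long exact sequence gives
\begin{equation}\label{les}
C'\subset C,\quad\hgt C\geq t,\quad\hgt(C/C')\geq t+1\quad\Longrightarrow\quad\hgt C'\geq t.
\end{equation}

Let $F$ be a compact connected oriented surface of genus $g(F)$, with an interval $I\subset\p F$ whose endpoints are $b_0$ and $b_1$. Fundamental groups are based at $b_0$.

\begin{definition}
A \emph{split subsurface} is a subsurface $S\subset F$ of positive genus whose boundary is the union of $I$ and an embedded arc from $b_0$ to $b_1$. Their isotopy classes, ordered by inclusion, form the poset $P(F)$. The complement $S^c$ is given this arc as its distinguished interval. If $\p F$ is connected and $g(F)>0$, then $P(F)$ has a largest element, which we identify with $F$, and we put $P^\circ(F)=P(F)-\{F\}$.
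\end{definition}

We have $P(F)_{<S}=P^\circ(S)$, $P(F)_{>S}=P(S^c)$ and $\pi_1F=\pi_1S*\pi_1S^c$. Throughout we use two standard consequences of the bigon criterion. Arcs and curves that are pairwise disjoint up to isotopy can be made simultaneously disjoint. Those disjoint from a given system may be regarded as arcs and curves in the surface cut along that system.

We need three known results.

\begin{theorem}\label{known}
\begin{enumerate}
\item \cite[Theorem 3.4 and \S4]{GKRW} The poset $P^\circ(F_{g,1})$ is $(g-3)$-connected, so it has height at least $g-1$.
\item \cite{Har}, \cite[\S4]{Wahl} Fix two points on different boundary circles of $F$. The complex $A(F)$ of systems of arcs joining them, with connected complement, is $(2g(F)-1)$-connected.
\item \cite{Min} Let $\hat F$ be closed of genus $g\ge2$, and let $x\in H_1(\hat F)$ be primitive. The full subcomplex $\mathcal C_x(\hat F)$ of the curve complex spanned by the curves that can be oriented to represent $x$ is $(g-3)$-acyclic.
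\end{enumerate}
\end{theorem}

Part (3) also holds with one boundary circle:
\begin{equation}\label{cx}
\hgt\mathcal C_x(F_{g,1})\geq g-1\qquad(g\geq1,\ x\text{ primitive}).
\end{equation}
For $g\leq2$ this only requires the complex to be nonempty. For $g\geq3$, cap off the boundary. The point preimages of the resulting simplicial map $\mathcal C_x(F)\to\mathcal C_x(\hat F)$ are Bass--Serre trees \cite[\S7]{KLS}, so this map is a homotopy equivalence.

We compare complexes by a chain level form of the usual nerve argument. Let $P\subset P(F)$ be closed under passing to smaller elements, and let $Y$ be a complex of curves or arcs avoiding $I$. Define
$$
D(P,Y)\subset C(P)\otimes C(Y)
$$
to be spanned by the products of a chain $S_1<\dots<S_p$ and a simplex $\sigma$ that can be isotoped off $S_p$. Either factor may be empty, so $D(P,Y)$ contains both $C(P)$ and $C(Y)$. Filter $D(P,Y)/C(Y)$ by the genus of $S_p$. The quotients are sums of the complexes
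\begin{equation}\label{first}
C(P^\circ(S))[1]\otimes C(Y_S),\qquad S\in P,
\end{equation}
where $Y_S$ consists of the simplices disjoint from $S$. By Theorem \ref{known}(1), the complex \eqref{first} has height at least $g(S)+\hgt Y_S$.

The next two lemmas are variants of results in \cite{GKRW} and \cite{Loo}.

\begin{lemma}\label{many}
For every $F$ we have $\hgt P(F)\geq g(F)$.
\end{lemma}

\begin{proof}
Let $F=F_{g,n}$ and induct on $2g+n$. If $n=1$, then either $g=0$ or $P(F)$ is a cone. If $n\geq2$, form $A(F)$ using a point outside $I$ on the first boundary circle and a point on another circle. Put $D=D(P(F),A(F))$. Since $A(F)_S=A(S^c)$, Theorem \ref{known}(2) and \eqref{first} give $\hgt D\geq g+1$.

Now filter $D/C(P(F))$ by the number $k\geq1$ of arcs. The quotients are sums of complexes $C(P(F_\sigma))[k]$, where $F_\sigma$ is $F$ cut along a system $\sigma$ of $k$ arcs. The first cut joins two boundary circles, and each later cut lowers the genus by at most one. Hence $g(F_\sigma)\geq g-k+1$. By induction the quotients have height at least $g+1$, and \eqref{les} finishes the proof.
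\end{proof}

\begin{lemma}\label{between}
Let $W=F_{w,2}$ with $w\geq1$. Let $L(W)$ be the complex of non-peripheral curves that separate the two boundary circles. Then $\hgt L(W)\geq w-1$.
\end{lemma}

\begin{proof}
We induct on $w$, the case $w=1$ being vacuous. Put $D=D(P(W),L(W))$. For a nonempty simplex $\sigma$, consider its curve nearest to $I$. This curve cuts $W$ into a piece $R\supset I$ of genus $a$ and a piece $W'$ of genus $w-a$, where $0<a<w$. Filtering $D/C(P(W))$ by decreasing $a$ gives sums of complexes
$$
C(P(R))[1]\otimes C(L(W')).
$$
These have height at least $a+1+(w-a-1)=w$. Together with Lemma \ref{many}, this gives $\hgt D\geq w$.

Next consider \eqref{first}. If $g(S)<w$, then $L(W)_S$ is a cone: its apex is the curve parallel to the boundary circle of $S^c$ that meets $S$. If $g(S)=w$, then \eqref{first} has height at least $w$. So $\hgt(D/C(L(W)))\geq w$, and \eqref{les} applies.
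\end{proof}

\subsection{Infinite cyclic monodromy}

\begin{proposition}\label{cyclic}
For $F=F_{g,1}$ and any $\rho:\pi_1F\to\Z$, we have $\hgt P(F;\rho)\geq g-1$.
\end{proposition}

\begin{proof}
For $\rho=0$ use Lemma \ref{many}. Otherwise we may divide $\rho$ by an integer, and assume that it is the intersection number with a primitive class $x$. The decomposition $H_1F=H_1S\oplus H_1S^c$ is orthogonal. So $S$ lies in $P=P(F;\rho)$ exactly when $x\in H_1S^c$, and in that case $\mathcal C_x(F)_S=\mathcal C_x(S^c)$. Put $D=D(P,\mathcal C_x(F))$. By \eqref{cx} and \eqref{first}, $\hgt D\geq g-1$. By \eqref{les} it remains to show that $\hgt(D/C(P))\geq g$.

A simplex $\sigma$ with $k\geq1$ curves cuts $F$ into $k$ pieces, arranged cyclically. Let $R$ be the piece containing $\p F$, and let $a$ be its genus. The split subsurfaces disjoint from $\sigma$ form the poset $P(R)$, and all of them lie in $P$. Deleting a curve from $\sigma$ leaves $R$ unchanged, or raises $a$, or leaves the empty simplex. We may therefore filter $D/C(P)$ by decreasing $a$. The quotients are sums of complexes of two kinds.

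If $k=1$, then $a=g-1$ and the summand is $C(P(R))[1]$. It has height at least $g$ by Lemma \ref{many}.

If $k\geq2$, then two curves of $\sigma$ separate $R$ from a surface $W\cong F_{w,2}$ with $w=g-1-a\geq1$. The other curves of $\sigma$ form an arbitrary, possibly empty, simplex of $L(W)$. The summand is $C(P(R))[2]\otimes C(L(W))$. By Lemmas \ref{many} and \ref{between}, it has height at least $a+2+(w-1)=g$.
\end{proof}

\subsection{Extensions and finite cyclic groups}

For $H\leq G$ and $\rho:\pi_1F\to G$, put
$$
P_H(F)=\{S\in P(F):\rho(\pi_1S)\subset H\}.
$$
Thus $P_1(F)=P(F;\rho)$.

\begin{definition}
Let $0<\lambda\leq1$ and $c\geq0$. The pair $(G,H)$ has \emph{type} $(\lambda,c)$ if $\hgt P_H(F_{g,1})\geq\lambda(g-c)$ for all $g$ and all $\rho:\pi_1F_{g,1}\to G$. The group $G$ has type $(\lambda,c)$ if $(G,1)$ does.
\end{definition}

Heights are non-negative, so $\lambda$ may always be decreased. If $H$ is normal, then $(G,H)$ has any type that $G/H$ has.

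\begin{lemma}\label{compose}
\begin{enumerate}
\item If $(G,H)$ has type $(\lambda,c)$ and $(H,K)$ has type $(\lambda,c')$, then $(G,K)$ has type $(\lambda,c+c')$.
\item If $G$ has type $(\lambda,c)$, then $\hgt P(F_{g,n};\rho)\geq\lambda(g-c)$ for all $n\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A chain in $P_H(F)$ that is not contained in $P_K(F)$ has a smallest member $S\notin P_K(F)$. Filter $C(P_H(F))/C(P_K(F))$ by the decreasing genus $s$ of this member. The quotients are sums of complexes
$$
C(P_K(S))[1]\otimes C(P_H(S^c)).
$$
Since $\rho(\pi_1S)\subset H$, these have height at least
$$
\lambda(s-c')+1+\lambda(g-s-c)=\lambda(g-c-c')+1.
$$
Now apply \eqref{les}.

(2) Use the same filtration with $H=G$ and $K=1$. Each $S$ has one boundary circle, so the hypothesis bounds $P_1(S)$. Lemma \ref{many} bounds $P(F)$ and $P(S^c)$.
\end{proof}

\begin{proposition}\label{abelian}
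An abelian group of rank $r$ has type $(1,r)$.
\end{proposition}

\begin{proof}
The image of any $\rho$ is a sum of at most $r$ cyclic groups. By Lemma \ref{compose}, it suffices to show that cyclic groups have type $(1,1)$. Proposition \ref{cyclic} does this for $\Z$, and it follows that $\Z^k$ has type $(1,k)$ for every $k$. It remains to treat $\Z/m$.

Fix $F=F_{g,1}$. For an abelian group $B$, put
$$
K(B)=\bigoplus_{\rho:H_1F\to B}C(P(F;\rho)).
$$
This chain complex is a functor of $B$. In degree $p$ it is
$$
K(B)_p=\bigoplus_{S_1<\dots<S_p}\Z[\Hom(H_1F/H_1S_p,B)],
$$
where the sum is over all chains in $P(F)$, and $H_1S_p$ is read as $0$ when $p=0$.

Let $B_\bullet$ be the nerve of the translation action of $m\Z$ on $\Z$. This is a simplicial abelian group with $B_k\cong\Z^{k+1}$, and $B_\bullet\to\Z/m$ is a weak equivalence. Each $H_1F/H_1S_p$ is free of finite rank, and finite products preserve weak equivalences. Hence $K(B_\bullet)_p$ is a resolution of $K(\Z/m)_p$ for every $p$. It follows that $K(\Z/m)$ is quasi-isomorphic to the total complex of $K(B_\bullet)$.

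The $k$th column of this total complex is $K(\Z^{k+1})[k]$. It has height at least $(g-k-1)+k=g-1$. Therefore $K(\Z/m)$ has height at least $g-1$, and so does each of its summands.
\end{proof}

By Proposition \ref{abelian} and Lemma \ref{compose}(1), a solvable group $G$ with $r(G)<\infty$ has type $(1,r(G))$. Lemma \ref{compose}(2) now gives Theorem \ref{acyclic}.

\subsection{Subgroups of finite index}

The next argument is in the spirit of the $k$-triviality condition of \cite{RW} and the pigeonhole argument of \cite{Put}.

\begin{proposition}\label{nonempty}
Suppose that $P_H(F_{m,1})\neq\emptyset$ for every $\rho:\pi_1F_{m,1}\to G$. Then $(G,H)$ has type $(\frac1{m+1},m-1)$. If $H$ has finite index $k$, the hypothesis holds with $m=k$.
\end{proposition}

\begin{proof}
Put $h(g)=\lfloor\frac{g+1}{m+1}\rfloor$, so that $h(g)\geq\frac{g-(m-1)}{m+1}$. We prove by induction on $g$ that $\hgt P_H(F)\geq h(g)$ for $F=F_{g,1}$. In this proof a collar of $I$ is also allowed as a split subsurface $U$, of genus zero.

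\emph{Claim.} Let $g\geq1$, and suppose that $i+1<h(g-j)+j$ for $2\leq j\leq g$. Then $H_iC(P_H(F))$ is generated by the images of the groups $H_iC(P_H(U))$, where $U$ is split of genus $g-1$.

We may assume $F\notin P_H(F)$, since otherwise $P_H(F)$ is a cone. Let $D$ be spanned by the products of a chain in $P_H(F)$ and a chain of proper split subsurfaces $U$ that contain all members of the first chain. For a fixed first chain, the permitted $U$ form a poset with a least element. So $D$ is acyclic.

Filter $D$ by $j=g(U^c)$, where $U$ is the smallest member of the second chain, and let $D_0=C(P_H(F))$. Then
$$
D_j/D_{j-1}=\bigoplus_{g(U)=g-j}C(P_H(U))[1]\otimes C(P^\circ(U^c)).
$$
By induction and Theorem \ref{known}(1), this has height at least $h(g-j)+j$. Hence $H_i(D_1)\cong H_{i+1}(D/D_1)=0$. But $D_1$ is the mapping cone of $\bigoplus_{g(U)=g-1}C(P_H(U))\to C(P_H(F))$, which proves the claim.

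Now let $0\le i<h(g)$, so that $g\geq m$. For $g-m<g'\leq g$ and $2\leq j\leq g'$ we have
$$
h(g'-j)+j\geq h(g-m-1)+2=h(g)+1>i+1.
$$
We may therefore apply the claim $m$ times. It shows that $H_iC(P_H(F))$ is generated by the images of the groups $H_iC(P_H(U))$ with $g(U^c)=m$.

For such a $U$, choose an element of $P_H(U^c)$, and a spine $V$ for it that is a wedge of circles at $b_0$. For $S\in P_H(U)$, regular neighborhoods of $S\cup V$ and of $I\cup V$ are elements $S'$ and $V'$ of $P_H(F)$. The assignment $S\mapsto S'$ preserves order, and $S\leq S'\geq V'$. So $C(P_H(U))\to C(P_H(F))$ is zero on homology. This completes the induction.

For the last assertion, view $F_{k,1}$ as the thickening of the ribbon graph with two vertices and $2k+1$ edges $e_i$, having the same cyclic order at both vertices. Put $b_0$ at one vertex and orient the edges away from it. Three of the cosets $H\rho(e_ie_1^{-1})$ coincide. A neighborhood of $I$ and those three edges is a split subsurface of genus one in $P_H(F_{k,1})$.
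\end{proof}

\section{The stable range for the space of surfaces}

We reduce to the universal cover of $X$, where the following theorem is available.

\begin{theorem}[{\cite[\S1.3 and \S7]{RW}}]\label{simply}
If $Y$ is simply connected and $\delta$ is any loop in $Y$, then
$$
H_a(\Sp_{h,1}(Y;\delta),\Sp_{h-1,1}(Y;\delta))=0\qquad\text{for }3a\leq2h-2.
$$
\end{theorem}

\begin{theorem}\label{general}
Suppose that $G=\pi_1X$ has type $(\lambda,c)$. Then for all $n\geq1$ and all $\gamma$,
$$
\Rel_q(g,n)=0\qquad\text{for }q<\min(\lambda,\tfrac23)\,(g-c)-\tfrac13.
$$
If $\lambda\leq\frac12$, the same holds for $q<\lambda(g-c)$.
\end{theorem}

\begin{proof}
Let $F=F_{g,n}$. For $f\in\Map_\gamma(F,X)$, let $P^+(f)$ be $P(F;f_*)$ with a least element adjoined, represented by a collar of $I$. This poset depends only on the path component of $f$, and is natural for diffeomorphisms. So the spaces $|P^+(f)|$ form a flat bundle $Y_g\to\Sp_{g,n}(X;\gamma)$ with contractible fibers. The rule $S\mapsto T\cup S$ lifts $T_\#$ to a map $Y_{g-1}\to Y_g$. Hence
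$$
\Rel_q(g,n)=H_q(Y_g,Y_{g-1}).
$$

Filter $|P^+(f)|$ by the full subcomplexes on those $S$ with $g(S^c)\leq j$, for $0\leq j\leq g$. The map $Y_{g-1}\to Y_g$ preserves this filtration, because it does not change $S^c$. The simplices that enter at stage $j$ are the chains whose least member $S$ has $g(S^c)=j$. For a fixed $S$, they span the chain complex $C(P(S^c;f_*))$.

Let $N_{g,j}$ be the covering space of $\Sp_{g,n}(X;\gamma)$ whose points carry a choice of $S\in P^+(f)$ with $g(S^c)=j$. The homology of the $j$th filtration quotient of the pair $(Y_g,Y_{g-1})$ is the abutment of a spectral sequence with
\begin{equation}\label{layer}
E^2_{a,b}=H_a(N_{g,j},N_{g-1,j};\mathcal H_b),\qquad\mathcal H_b=H_bC(P(S^c;f_*)).
\end{equation}
By Lemma \ref{compose}(2), the local system $\mathcal H_b$ vanishes for $b<\lambda(j-c)$.

We next identify $N_{g,j}$. The mapping class group of $F$ acts transitively on split subsurfaces of a given genus. Spaces of arcs have contractible components \cite{Gra}, so the group of diffeomorphisms preserving the isotopy class of $S$ is equivalent to $\Diff(S,\p)\times\Diff(S^c,\p)$. Restricting maps to $S^c$ therefore gives, up to equivalence, a fibration
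$$
N_{g,j}\longrightarrow B_j.
$$
Here $B_j$ is the homotopy orbit space, under $\Diff(S^c,\p)$, of the space of maps $S^c\to X$ that agree with $\gamma$ on $\p F-I$ and restrict to a null-homotopic loop $\delta$ on the splitting arc. It does not depend on $g$.

A point of the fiber is a surface $S$ of genus $g-j$ with a map to $X$ that is constant on $I$, equal to $\delta$ on the arc, and trivial on $\pi_1$. Such a map has a unique based lift to the universal cover $\tilde X$. So the fiber is $\Sp_{g-j,1}(\tilde X;\tilde\delta)$. The map $N_{g-1,j}\to N_{g,j}$ lies over $B_j$ and is $T_\#$ on fibers, and $\mathcal H_b$ is pulled back from $B_j$.

By Theorem \ref{simply} and the relative Serre spectral sequence, \eqref{layer} vanishes for $3a\leq2(g-j)-2$. For $j=g$, where $N_{g-1,j}$ is empty, this condition is vacuous. Put $\lambda'=\min(\lambda,\frac23)$. A nonzero term in \eqref{layer} then has
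$$
a+b\ \geq\ \tfrac23(g-j)-\tfrac13+\max(0,\lambda(j-c))\ \geq\ \lambda'(g-c)-\tfrac13.
$$
This proves the first statement. For the second, note that an integer $a\geq(2h-1)/3$ satisfies $a\geq h/2$ for every integer $h\geq0$.
\end{proof}

Taking $(\lambda,c)=(1,r)$ proves Theorem \ref{main}(1).

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (a). Every $\rho:\pi_1F_{m,1}\to G$ is induced by a map that is constant on $I$. Up to homotopy and diffeomorphism this map is in the image of $T_\#$, so $P(F_{m,1};\rho)\neq\emptyset$. Proposition \ref{nonempty} and Theorem \ref{general} give (b). Conversely, (b) in degree zero gives (a).

By Propositions \ref{abelian} and \ref{nonempty} and Lemma \ref{compose}, a group satisfying (c) has some type $(\lambda,c)$, so it satisfies (b). Applying Proposition \ref{nonempty} to each step of a chain of subgroups gives the stated constants for finite groups.

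Finally assume (b). Any finitely generated subgroup of $G$ is the image of $\pi_1F_{g,1}$ for some $g$. Since $T_\#$ is onto on $\pi_0$ for $g>c$ and preserves images, we may take $g\leq c$. So $G$ has rank at most $2c$. By a theorem of Lubotzky and Mann \cite{LM}, a finitely generated residually finite group of finite rank has a solvable subgroup $H$ of finite index. The quotients in the derived series of $H$ have finite rank, which gives (c).
\end{proof}

\section{Comparison with the infinite loop space}

\subsection{Surfaces with boundary}

We apply \cite[Theorem 1.5]{GRW2} in dimension two, with the tangential structure $BSO(2)\times X\to BO(2)$. It says that for $n\geq1$, if some $\Sp^\circ_{g,n}(X;\gamma)$ is nonempty, then
$$
\alpha:\operatorname*{hocolim}_{g\to\infty}\Sp^\circ_{g,n}(X;\gamma)\longrightarrow\Omega^\infty_0(\CP\wedge X_+)
$$
is a homology isomorphism. The nonemptiness condition holds when $G$ is finitely generated and $\gamma$ is null-homologous.

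The map $T_\#$ preserves both $\Sp^\circ$ and its complement. So Theorem \ref{main}(1) shows that $H_q(\Sp^\circ_{g,n})\to H_q(\Sp^\circ_{g+1,n})$ is an isomorphism when $3(q+1)\leq2(g+1-r)-2$. This proves Theorem \ref{main}(2) for $n\geq1$.

To deduce Corollary \ref{torelli}, replace $G$ by the image of $\mu$, which does not increase $r(G)$, and take $X=BG$. The components of $\Map_\gamma(F_{g,1},BG)$ are contractible, so the component of $\Sp^\circ_{g,1}(BG;\gamma)$ determined by $\mu$ is $B\Gamma_g(\mu)$. In the stated range $T_\#$ is bijective on components, and hence is an isomorphism on $H_q$ of each of them. For finite $G$, the map $\CP\wedge BG_+\to\CP$ is a rational equivalence. Each component of $\Omega^\infty\CP$ has rational cohomology $\Q[\kappa_1,\kappa_2,\dots]$ \cite{MW}, and the corollary follows.

\subsection{Closed surfaces}

We adapt the method of \cite[\S11]{RW}. For a closed surface $\hat F$ and $f:\hat F\to X$, let $Z_0(f)$ be the space of triples consisting of a point $z\in\hat F$, a nonzero tangent vector at $z$, and a path from $f(z)$ to $x_0$. Let $Z_p(f)\subset Z_0(f)^{p+1}$ be the open subspace where the points are distinct.

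This is a nonempty topological flag complex in which every finite set of vertices has a common neighbor. By \cite[Theorem 6.2]{GRW1}, its realization is weakly contractible. Performing the construction fiberwise gives a semi-simplicial space $M_\bullet$ with a weak equivalence
$$
|M_\bullet|\to\Sp^\circ_{g,0}(X).
$$
Thickening the points to discs, and using the paths to make $f$ constant on them, identifies $M_p$ with $\Sp^\circ_{g,p+1}(X;x_0)$ up to equivalence. The face maps and the augmentations $\epsilon_p:M_p\to\Sp^\circ_{g,0}(X)$ fill in discs.

The Pontryagin--Thom map commutes with filling in discs, up to homotopy and translation. So by the case $n\geq1$, each $\alpha\epsilon_p$ is an isomorphism on $H_q$ for $3q\leq2(g-r)-3$. Since $\epsilon_{p-1}d_i=\epsilon_p$, all the face maps $d_i$ induce the same isomorphism in these degrees.

Consider the spectral sequence $E^1_{p,q}=H_q(M_p)\Rightarrow H_{p+q}(\Sp^\circ_{g,0}(X))$. In the rows just described, $d^1$ is alternately zero and an isomorphism. Thus $E^2_{0,q}=H_q(M_0)$, and $E^2_{p,q}=0$ for $p>0$. It follows that $\epsilon_0$, and therefore $\alpha$, is an isomorphism on $H_q$ in this range. This completes the proof of Theorem \ref{main}.

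\subsection{Sharpness}\label{sharp}

The space $\Omega^\infty\CP$ is a direct factor of $\Omega^\infty(\CP\wedge X_+)$. So the classes $\kappa_i$ are algebraically independent on every component of the target of $\alpha$. On $\Sp^\circ_{g,n}(X;\gamma)$ they are pulled back from the mapping class group of the closed surface. There, for $g\geq2$, Morita \cite{Mor} proved that $\kappa_{\lfloor g/3\rfloor+1}$ is rationally a polynomial in the lower classes. Hence $\alpha^*$ is not injective in degree $2\lfloor g/3\rfloor+2$, and the slope $2/3$ cannot be improved for any $X$.

Now let $X$ be the $r$-torus with $r\ge1$, and let $\gamma$ be constant. Define $H_1(F_{r,1})\to\Z^r$ on a symplectic basis by sending $a_1,\dots,a_r$ to a basis and each $b_i$ to zero. The image of $H^1(X)$ is then isotropic of rank $r$. No such subgroup exists in genus $r-1$, so $\Rel_0(r,1)\neq0$. Theorem \ref{main}(1) gives $\Rel_0(g,1)=0$ for all $g>r$.

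\section{A background space without stability}

We prove Theorem \ref{counter} by constructing, for every $g>k$, a nonzero homomorphism $\Gamma_g(\mu)\to\Z$ that vanishes on $\Gamma_{g-1}(\mu)$. It will be an Euler number. Detecting unstable linear algebra with the tangent bundle of a sphere is a classical idea, and unstable linear algebra was used by Evans \cite{Ev} to produce Nielsen inequivalent generating sets. The point here is to treat all genera with one finitely generated group.

\subsection{The ring}

For $d\geq2$, let $Y_d\cong S^{d^2-1}$ be the unit sphere in $\Mat_d(\R)$. We identify $\Mat_d(\R)$ with $\R^{d^2}$ by stacking columns. Let $R_d$ be the ring of continuous maps $Y_d\to\Mat_d(\R)$. Let $R\subset\prod_dR_d$ be the unital subring generated by four elements $t,s,\xi,\xi'$, defined in each factor as follows:
\begin{itemize}
\item $t$ is the constant shift matrix, with $te_i=e_{i+1}$ for $i<d$ and $te_d=0$;
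\item $\xi$ is the inclusion $Y_d\subset\Mat_d(\R)$;
\item $s$ and $\xi'$ are the transposes of $t$ and $\xi$.
\end{itemize}
A matrix in $GL_d(R)$ has a $d$th component, which is a map $Y_d\to GL_{d^2}(\R)$. We write $E_m(R)$ for the group generated by the elementary $m\times m$ matrices, and $\sigma_v$ for the reflection in $v^\perp$.

\begin{lemma}\label{matrix}
For each $d\geq2$ there is $u\in GL_d(R)$ with $1\oplus u\in E_{d+1}(R)$, whose $d$th component is $v\mapsto\sigma_v\sigma_{e_1}$.
\end{lemma}

\begin{proof}
In each factor, $1-ts$ and $1-st$ are the projections onto the first and last basis vectors. Hence
$$
\varepsilon=(1-ts)s^{d-1}(1-st)t^{d-1}(1-ts)
$$
is the matrix unit $E_{11}$ in the $d$th factor and zero in all others. Let $x\in R^d$ be the column with entries $\xi t^i\varepsilon$, and $y$ the row with entries $\varepsilon s^i\xi'$, for $0\leq i<d$. Then $x\varepsilon=x$ and $\varepsilon y=y$. Also $yx=\varepsilon$, because $\xi$ has norm one. These three relations give
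$$
\left[\begin{pmatrix}1&y\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-x&1\end{pmatrix}\begin{pmatrix}1&y\\0&1\end{pmatrix}\right]^2
=\begin{pmatrix}1-\varepsilon&y\\-x&1-xy\end{pmatrix}^2
=\begin{pmatrix}1-2\varepsilon&0\\0&1-2xy\end{pmatrix}.
$$
The same identity holds for $y'=(\varepsilon,0,\dots,0)$ and the column $x'$ with the same entries. Take $u=(1-2xy)(1-2x'y')$. At a point $v\in Y_d$, the matrices $xy$ and $x'y'$ are the orthogonal projections onto $v$ and $e_1$.
\end{proof}

Put $\Lambda=\Mat_3(R)$. Let $Q$ be a free group of rank $h=30$. Let $\theta:Q\to GL_3(R)$ send its generators to the elementary matrices $1+aE_{ij}$, where $i\neq j$ and $a\in\{1,t,s,\xi,\xi'\}$. The induced ring homomorphism $\theta:\Z[Q]\to\Lambda$ is onto. Write $\eta\mapsto\bar\eta$ for the anti-involution of $\Z[Q]$ that inverts group elements.

\begin{lemma}\label{bar}
Every element of $\Lambda$ has the form $\theta(\eta)$ with $\theta(\bar\eta)=0$.
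\end{lemma}

\begin{proof}
Such elements form a two-sided ideal, since $\theta$ is onto. Let $p,p'\in Q$ map to $1+E_{12}$ and $1+E_{23}$, and put $\eta=(p-1)(p'-1)$. Then $\theta(\eta)=E_{13}$ and $\theta(\bar\eta)=E_{23}E_{12}=0$. The element $E_{13}$ generates the unit ideal.
\end{proof}

\subsection{Realizing elementary matrices}

Let $F=F_{g,1}$ with $g=h+m$, and let $a_i,b_i$ be standard generators of $\pi=\pi_1F$. Define $\nu:\pi\to Q$ by sending $a_1,\dots,a_h$ to the generators of $Q$, and all other standard generators to $1$. Let $Z$ be the right $\Lambda$-module of crossed homomorphisms $z:\pi\to\Lambda$, so that
$$
z(\omega\omega')=z(\omega)+\theta\nu(\omega)z(\omega').
$$
Evaluation on the generators identifies $Z$ with $\Lambda^{2g}$. Mapping classes that preserve $\nu$ act $\Lambda$-linearly on $Z$ by precomposition.

\begin{lemma}\label{realize}
If $m\geq2$, every matrix in $1_{2h}\oplus E_{2m}(\Lambda)$ is induced by a mapping class that preserves $\nu$.
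\end{lemma}

\begin{proof}
Let $\tilde F$ be the $Q$-cover defined by $\nu$, and let $L$ be its first homology relative to the fiber over the basepoint. Then $L$ is the free $\Z[Q]$-module on the lifts of the standard generators, and $Z=\Hom_{\Z[Q]}(L,\Lambda)$. Suppose that $c$ is a simple closed curve with $\nu(c)=1$, and let $\tilde c$ be a lift. The Dehn twist $\tau_c$ preserves $\nu$, and acts on $L$ by
$$
\ell\longmapsto\ell+\sum_{v\in Q}(\ell\cdot v\tilde c)\,v\tilde c.
$$

Let $a$ and $b$ be any standard generators in two different handles among the last $m$. Represent them by disjoint simple closed curves, and let $a^*$ and $b^*$ be the other generators of those handles. The surface cut along $a$ and $b$ still maps onto $Q$. So for any $w\in Q$, it contains a path from the left side of $a$ to the left side of $b$ whose lift joins $\tilde a$ to $w\tilde b$. We can make this path embedded by pushing its self-intersections off its end and across the boundary circle. This does not change $w$, since $\nu(b)=1$.

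The band sum of $a$ and $b$ along the resulting arc is a simple closed curve $c$ with a lift homologous to $\tilde a+w\tilde b$. By the twist formula, $\tau_c\tau_a^{-1}\tau_b^{-1}$ acts by
$$
\tilde a^*\mapsto\tilde a^*\pm w\tilde b,\qquad\tilde b^*\mapsto\tilde b^*\pm w^{-1}\tilde a,
$$
and fixes the other basis elements. The signs do not depend on $w$. By composing such maps and their inverses, we may replace $w$ and $w^{-1}$ by $\eta$ and $\bar\eta$ for any $\eta\in\Z[Q]$.

By Lemma \ref{bar}, we can therefore add any left multiple of $z(b)$ to $z(a^*)$ and leave all other coordinates of $z$ fixed. This gives the elementary matrices whose two indices lie in different handles. The remaining ones are commutators of these.
\end{proof}

\subsection{The proof of Theorem \ref{counter}}

The value of $z\in Z$ on the boundary loop is
$$
z(\p)=\sum_{i\leq h}(\theta\nu(a_i)-1)z(b_i).
$$
The map $z\mapsto z(\p)$ is onto $\Lambda$, because the $E_{ij}$ with $i\ne j$ generate $\Lambda$ as a right ideal. Let $Z^\p$ be its kernel.

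Put $k=h+1$. Let $Z_0\subset Z^\p$ consist of the elements that vanish on the generators of all handles after the $k$th. This module does not depend on $g\geq k$. It is a direct summand of $\Lambda^{2k}$, so it has a finite generating set $z_1,\dots,z_l$. Define
$$
\mu=(z_1,\dots,z_l;\nu):\pi_1F_{k,1}\longrightarrow\Lambda^l\rtimes Q,
$$
and let $G$ be the image. Then $G$ is finitely generated and $\mu(\p)=1$.

Fix $g=h+m>k$, and put $d=6(m-1)$. The group $\Gamma_g(\mu)$ consists of the mapping classes that preserve $\nu$ and fix $Z_0$ pointwise. It preserves $Z^\p$ and acts trivially on $Z/Z^\p\cong\Lambda$. It therefore acts on
$$
Z^\p/Z_0=\Lambda^{2(m-1)}
$$
through $GL_{2(m-1)}(\Lambda)=GL_d(R)$. Taking $d$th components, each $\psi\in\Gamma_g(\mu)$ gives a map
$$
J_\psi:Y_d\longrightarrow GL_{d^2}(\R).
$$
Composition of mapping classes corresponds to pointwise multiplication, in the opposite order.

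We check that $\det J_\psi>0$. At a point of $Y_d$, the homomorphism $\theta\nu$ specializes to a representation $\pi\to SL_{3d}(\R)$. The filtration $Z_0\subset Z^\p\subset Z$ is split as a filtration of $\Lambda$-modules, and $\psi$ acts trivially on its two outer quotients. So $\det J_\psi$ at this point equals the determinant of $\psi$ on the crossed homomorphisms $\pi\to\R^{3d}$.

More generally, for any representation $\rho:\pi\to SL_{3d}(\R)$, precomposition with $\psi$ is an isomorphism from the crossed homomorphisms for $\rho$ to those for $\rho\psi$. In the coordinates given by the generators, its determinant is a nowhere zero continuous function of $\rho\in SL_{3d}(\R)^{2g}$. This space is connected. At the trivial representation the determinant is $1$, because $\psi$ acts symplectically on $H^1(F)$. Hence it is always positive.

We thus obtain a homomorphism
$$
e:\Gamma_g(\mu)\longrightarrow\pi_{d^2-1}(GL^+_{d^2}(\R))\longrightarrow\pi_{d^2-1}(\R^{d^2}-\{0\})\cong\Z.
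$$
The second map evaluates at a nonzero vector, and does not depend on which vector is used.

An element $\psi\in\Gamma_{g-1}(\mu)$ fixes the crossed homomorphisms supported on the last handle. So $J_\psi$ fixes a constant nonzero vector, and $e(\psi)=0$.

On the other hand, take $u$ from Lemma \ref{matrix}. Then $1_6\oplus u$ lies in $E_{6m}(R)=E_{2m}(\Lambda)$. By Lemma \ref{realize}, there is a mapping class $\psi$ that preserves $\nu$ and acts on $Z$ as the identity on the first $2k$ coordinates and as $u$ on the others. It fixes $Z_0$ pointwise, so it lies in $\Gamma_g(\mu)$. The integer $e(\psi)$ is the degree of the self-map
$$
v\longmapsto\sigma_v\sigma_{e_1}e_1=2\langle v,e_1\rangle v-e_1
$$
of $S^{d^2-1}$. This sphere has odd dimension, so the degree is $2$. Thus $e$ is nonzero and vanishes on $\Gamma_{g-1}(\mu)$, which proves Theorem \ref{counter}. \qed

\end{document}
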